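\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\lm}{\lambda_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{\bf A mobility edge for the outliers of inhomogeneous random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the largest variance of an $N\times N$ inhomogeneous random matrix is of order $1/\log N$, the matrix can have polynomially many eigenvalues outside $[-2,2]$, and the usual theory of the BBP transition no longer applies. We study this regime for Gaussian matrices with a vertex-transitive stochastic variance profile. We find one quantity, built from the density of states and the Green function of the underlying Markov chain, that governs the outlier eigenvectors. If it is polynomially small, almost all of them are localized. If it is polynomially large and the chain has a mild spectral gap, almost all of them spread over polynomially many sites. No tree-like or mean-field structure is assumed. For the hypercube the resulting mobility edge is explicit and lies at $2.062\ldots$. The same quantity gives a second phase transition for a rank-one deformation of generic strength: the BBP eigenvector either survives among the other outliers with its classical overlap, or breaks up into polynomially many eigenvectors. The proofs use Brownian pruning, a two-sided comparison of the resolvent with the Markov chain, and a first-moment inequality for resonances.
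\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Deformed Wigner matrices}

Let $H$ be a Wigner matrix, normalized so that its spectrum fills $[-2,2]$, and let $X=H+auu^T$ with $u$ a unit vector. For $a>1$ the BBP transition, named after Baik, Ben Arous and P\'ech\'e \cite{BBP}, produces two effects; see \cite{FK,BGN}.
\begin{itemize}
\item[\bf (I)] {\bf Eigenvalue.} One eigenvalue of $X$ converges to $\rho_a:=a+1/a$.
\item[\bf (II)] {\bf Eigenvector.} Its unit eigenvector $v$ satisfies $\langle v,u\rangle^2\to1-a^{-2}$.
\end{itemize}
The proofs of both statements use that $H$ has no spectrum near $\rho_a$.

\subsection{Inhomogeneous random matrices}

Now let $H=(\sigma_{xy}W_{xy})$, where $P=(\sigma_{xy}^2)$ is a symmetric stochastic matrix, and put $\sigma_N^*=\max\sigma_{xy}$. For sub-Gaussian entries, the condition
\begin{equation}\label{eq:old}
\sigma_N^*\sqrt{\log N}\to0
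\end{equation}
gives $\|H\|\to2$, and it is sharp \cite{BvH,ASTY}. Geng, Liu and Zou \cite{GLZ} proved (I) under \eqref{eq:old} for spikes of bounded support, and found the fluctuations of the outliers in the Gaussian case under a stronger condition. Arbitrary spike directions were recently covered in \cite{GHLZ}. For denser profiles see also \cite{Au,BCSvH}. Under \eqref{eq:old} the first-order behaviour does not depend on the geometry of $P$.

These results stop at the critical scale, where $\sigma_N^*\sqrt{\log N}$ has order one. There, rare local configurations of the entries can give $H$ polynomially many outliers of its own. Two questions arise.
\begin{itemize}
\item {\bf Question 1.} {\it Are the outlier eigenvectors of $H$ localized, or do they spread over many such configurations? How does the answer depend on $P$?}
\item {\bf Question 2.} {\it Does {\rm (II)} persist when $\rho_a$ is surrounded by outliers of $H$?}
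\end{itemize}

Question 1 asks for a mobility edge, that is, an energy separating localized from delocalized eigenvectors. For general sparsity patterns, Shou and van Handel \cite{SvH} studied approximate top eigenvectors on either side of the critical scale. At the critical scale, the closest results concern the Erd\H os--R\'enyi graph. Alt, Ducatez and Knowles showed that its outlier eigenvectors live near vertices of large degree \cite{ADK1}, and that the extreme $N^\mu$ of them are each localized near one vertex if $\mu<1/24$ \cite{ADK2}. They left open whether the others can spread over many such vertices, as Tarzia \cite{Tar} predicted.

The expected mechanism is the resonant delocalization found on trees by Aizenman and Warzel \cite{AW1}. See \cite{AW2} for sufficient conditions on more general graphs, and \cite{ASW} for the complete graph. Mobility edges have since been located for L\'evy matrices \cite{ABL} and for the Anderson model on regular trees and random regular graphs \cite{AL,LL}. These three results rest on recursions on a tree. On $\mathbb Z^n$, $n\ge3$, the recent preprint \cite{OA} announces an interval of absolutely continuous spectrum at weak disorder. Our aim is to locate the transition in a general geometry.

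\subsection{Models and main results}

\begin{definition}[Critical inhomogeneous random matrices]\label{def}
Let $W$ be real symmetric with independent centered Gaussian entries, of variance $1$ off the diagonal and $2$ on it. Let $H=(\sigma_{xy}W_{xy})_{x,y\in[N]}$, where $P=(\sigma_{xy}^2)$ is symmetric and stochastic, and put $d=(\sigma_N^*)^{-2}$. For a fixed $K\ge2$ we assume the following.
\begin{itemize}
\item[\bf (A1)] ({\bf Critical sparsity}) $K^{-1}\log N\le d\le K\log N$.
\item[\bf (A2)] ({\bf Comparable variances}) $P_{xx}>0$, and all nonzero entries of $P$ are at least $1/(Kd)$.
\item[\bf (A3)] ({\bf Transitivity}) The permutations of $[N]$ that preserve $P$ act transitively.
\end{itemize}
We write $x\sim y$ if $P_{xy}>0$, and $B(x,t)$ for the balls of this graph.
\end{definition}

Some statements also use a bound on the second largest eigenvalue of $P$:
\begin{equation}\label{G}
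1-\lambda_2(P)\ge d^{-2+1/K}.\tag{G}
\end{equation}
For $a>1$ and a unit vector $u$, write $u^2=(u_x^2)_x$ and set
\[
\nu(E)=\frac1N\E\,\#\{j:\lambda_j(H)\ge E\},\qquad
\Theta_a=\sum_{k\ge0}a^{-2k}P^k,\qquad
\Lambda_a(u)=\sum_x\sqrt{(\Theta_au^2)_x}.
\]
The \emph{resonance number} is
\begin{equation}\label{eq:R}
R_a(u)=\nu(\rho_a)\,\Lambda_a(u),\qquad R_a=R_a(e_x).
\end{equation}
It decreases in $a$. By (A3), $R_a$ does not depend on $x$, and $R_a(u)\ge R_a$ by concavity.

\begin{theorem}[Mobility edge]\label{thm:edge}
Fix $a>1$ and $\delta,\eps>0$, and assume $N\nu(\rho_a)\ge N^\delta$. With probability tending to one, all but a fraction $o(1)$ of the unit eigenvectors $\phi$ of $H$ with eigenvalue at least $\rho_a$ have the following property.
\begin{itemize}
\item[\rm(i)] If $R_a\le N^{-\delta}$, there is a ball $B$ of radius $(\log d)^7$ with $\sum_{x\notin B}\phi_x^2\le1/d$.
\item[\rm(ii)] If $R_a\ge N^{\delta}$ and \eqref{G} holds, then $\sum_{x\in A}\phi_x^2\le1/d$ for every set $A$ with $|A|\le N^{-\eps}R_a$.
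\end{itemize}
\end{theorem}

The ball in (i) has $N^{o(1)}$ vertices. Almost all the eigenvalues counted in the theorem are $\rho_a+o(1)$, so it describes the eigenvectors at energy $\rho_a$. We turn to Question 2.

\begin{theorem}[Survival and break-up of the BBP eigenvector]\label{thm:bbp}
Let $u$ be any deterministic unit vector. Let $a$ be independent of $H$ and uniform on a fixed compact interval in $(1,\infty)$. Let $(\lambda_j,v_j)$ be the eigenpairs of $X=H+auu^T$, and put $w_j=\langle v_j,u\rangle^2$. For fixed $\delta,\eps>0$ the following hold with probability tending to one.
\begin{itemize}
\item[\rm(i)] If $R_a(u)\le N^{-\delta}$, some $j$ has $|\lambda_j-\rho_a|\le\eps$ and $|w_j-(1-a^{-2})|\le\eps$.
\item[\rm(ii)] If $R_a(u)\ge N^{\delta}$, and either \eqref{G} holds or $R_a\le N^{-\delta}$, then $\max_jw_j\le\eps$.
\item[\rm(iii)] If $R_a\le N^{-\delta}$, the indices $j$ with
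\[
|\lambda_j-\rho_a|\le\eps,\qquad N^{-\eps}\le w_j\,(1+R_a(u))^2\le N^{\eps}
\]
satisfy $\sum w_j\ge1-a^{-2}-\eps$.
\end{itemize}
\end{theorem}

\begin{remark}(Geometry)
The series $\Theta_a$ also appears in the covariance of the outlier fluctuations in \cite{GLZ}. At critical sparsity it acts at first order: it decides whether the outlier has an eigenvector of its own.
\end{remark}

\begin{remark}(Scope)
We do not treat the windows $R_a=N^{o(1)}$ and $R_a(u)=N^{o(1)}$, beyond Theorem \ref{thm:bbp}(iii). Condition \eqref{G} enters only through Lemma \ref{lem:const}, and we do not know how to remove it. Theorem \ref{thm:bbp} is a statement about Lebesgue-most spike strengths, not about each one. We do not claim that the size $R_a$ in Theorem \ref{thm:edge}(ii) is optimal.
\end{remark}

\subsection{Applications}

For many graphs $\nu$ has an explicit exponential rate. Define the increasing function
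\[
I(a)=\max_{0\le\theta<a/2}\Big\{\theta\rho_a-\theta^2+\tfrac12\log\Big(1-\frac{2\theta}a\Big)\Big\}.
\]

\begin{proposition}\label{prop:rate}
Suppose that all nonzero entries of $P$ equal $1/d$, and that two distinct vertices have at most $K$ common neighbours. Then $\nu(\rho_a)=e^{-d(I(a)+o(1))}$ for each $a>1$.
\end{proposition}

\noindent{\bf Model 1: The hypercube.}
Let $N=2^n$ and $d=n+1$, and let $P$ be uniform on the closed neighbourhoods in $\{0,1\}^n$. The spectral gap is $2/d$, so \eqref{G} holds. In Appendix \ref{app} we show that $\Lambda_a(e_x)=e^{n(S(a)+o(1))}$, with the decreasing function
\begin{equation}\label{eq:S}
S(a)=\frac{a^2+3}8\log\frac{a^2+3}{a^2+1}+\frac{a^2-1}8\log\frac{a^2-1}{a^2+1}.
\end{equation}
Define $a_1,a_2,a_3$ by $I(a_1)=S(a_1)$, $I(a_2)=\frac12\log2$ and $I(a_3)=\log2$. Numerically,
\[
a_1\approx1.282,\qquad a_2\approx1.535,\qquad a_3\approx2.013.
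\]
The spectrum of $H$ extends to $\rho_{a_3}\approx2.510$. The mobility edge is $\rho_{a_1}\approx2.062$: typical eigenvectors spread over polynomially many sites in $(2,\rho_{a_1})$ and are localized in $(\rho_{a_1},\rho_{a_3})$. The BBP eigenvector of a one-site spike appears at $a_1$, and that of the constant spike appears at $a_2$. Neither is the top eigenvector until $a$ reaches $a_3$.

\medskip\noindent{\bf Model 2: Expanders.}
Suppose all nontrivial eigenvalues of $P$ are $o(1)$. Then $P^k_{xy}\ge1/(2N)$ for some $k=o(\log N)$, so $\Lambda_a(u)=N^{1/2+o(1)}$ for every $u$. Both transitions occur at the energy above which $H$ has $N^{1/2+o(1)}$ eigenvalues. For Ramanujan Cayley graphs of girth at least five and degree $b\log N$, with loops added, this is where $I(a)=1/(2b)$.

\medskip\noindent{\bf Model 3: Random band matrices.}
Let $P_{x\,\cdot}$ be uniform on a box centered at $x$, in a torus of fixed dimension. Then $\Lambda_a(e_x)\le\sum_ka^{-k}|B(x,k)|^{1/2}=N^{o(1)}$, so localization holds at every energy above $2$. If $u$ is constant on a cube of $n$ sites, then $R_a(u)=N^{o(1)}\nu(\rho_a)\sqrt n$. A wide spike therefore breaks up into $N^{o(1)}n\,\nu(\rho_a)^2$ eigenvectors once this number is large.

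\subsection{Method and structure}

The heuristic behind \eqref{eq:R} is Mott's criterion. A state created by $u$ at energy $\rho_a$ has amplitude $t_x=\sqrt{(\Theta_au^2)_x}$ at $x$. A local state near $x$ has energy within $t_x$ of $\rho_a$ with probability about $\nu(\rho_a)t_x$. So $R_a(u)$ is the expected number of resonances. The following theorem makes this precise.

\begin{theorem}\label{thm:res}
Fix $\delta,\eps>0$ and a compact interval $\mathcal I\subset(1,\infty)$. Uniformly over unit vectors $u$, and over $a\in\mathcal I$ outside a deterministic set of measure $o(1)$, the resolvent $G=(\rho_a-H)^{-1}$ satisfies the following with probability $1-o(1)$.
\begin{itemize}
\item[\rm(i)] If $R_a(u)\le N^{-\delta}$, then $\big|\|Gu\|^2-(a^2-1)^{-1}\big|\le\eps$.
\item[\rm(ii)] If $R_a\le N^{-\delta}$, then $N^{-\eps}\le\|Gu\|/(1+R_a(u))\le N^\eps$.
\item[\rm(iii)] If \eqref{G} holds, then $\|Gu\|^2\ge N^{-\eps}R_a(u)$.
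\end{itemize}
\end{theorem}

The proof has three steps.
\begin{itemize}
\item[\bf (i)] {\bf Pruning.} We show that every outlier is caused by a small ball. We run $H$ as a Brownian motion and delete each vertex when its neighbourhood first becomes atypical. Deletions only decrease a barrier function, so It\^o's formula applies although the deleted set depends on $H$. The barrier is in the spirit of \cite{BSS}, and it moves along characteristics as in \cite{vSW}.
\item[\bf (ii)] {\bf Comparison with the Markov chain.} We bound resolvent entries above and below by $\sqrt{\Theta_a}$, at distances of order $\log N$. The averages involved are those of the diffusion equation in \cite{EKYY}. We use maximum principles with the barriers $(\Theta_au^2)^{1\mp\eps}$, and never expand in paths.
\item[\bf (iii)] {\bf Counting resonances.} Localization follows by the fractional moment method \cite{AM}. For delocalization we resample one ball to create a resonance there, and use that the masses of all balls add up to at most $N^{o(1)}$.
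\end{itemize}

{\bf Comparison with existing proof strategies.} The argument of \cite{AW1,AW2} uses a second moment, and so must control correlations between resonances. Ours uses only a first moment. This is what allows graphs with many short cycles. Unlike \cite{ADK2}, we need no bound on eigenvalue spacings, but we obtain almost all eigenvectors rather than all.

{\bf Structure of the paper.} Section \ref{sec:pre} collects local estimates. Sections \ref{sec:prune} and \ref{sec:comp} carry out the first two steps. Sections \ref{sec:loc} and \ref{sec:deloc} treat the two phases, and Section \ref{sec:proofs} proves Theorems \ref{thm:edge} and \ref{thm:bbp}. Appendix \ref{app} computes the rates.

\section{Local estimates}\label{sec:pre}

\subsection{Conventions}

Fix a compact interval $\mathcal I\subset(1,\infty)$ and $E_0\in(2,\min_{\mathcal I}\rho_a)$. Throughout,
\[
a\in\mathcal I,\quad E=\rho_a,\quad m=1/a,\quad G=(E-H)^{-1},\quad f=\Theta_au^2,
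\]
and estimates are uniform in $a$ and $u$. Thus $m=\int(E-t)^{-1}\mu_{sc}(dt)$, where $\mu_{sc}$ is the semicircle law. Constants $c,C$ may depend on all fixed parameters. We have
\begin{equation}\label{eq:f}
f=u^2+m^2Pf,\qquad \textstyle\sum_xf_x\le C,\qquad f_y\le Cd\,f_x\ \text{ for }y\sim x.
\end{equation}
Set
\[
\ell=\lceil\log^2d\rceil,\quad r=\ell^3,\quad B_x=B(x,r),\quad \alpha=\tfrac1{10K},\quad\omega=\exp(d^\alpha).
\]
The letter $Q$ denotes $\exp((\log d)^C)$, where $C$ may change from line to line. Balls of radius $O(r)$ have at most $Q$ vertices. Also $Q\ll\omega$, $\omega^{Cr}=N^{o(1)}$, and $e^{-c\ell}$ is smaller than any negative power of $d$.

An event holds \emph{w.h.p.} if it fails with probability $o(1)$. It holds \emph{w.o.p.} (with overwhelming probability) if it fails with probability $O(N^{-A})$ for every $A$. An event is \emph{rare} if its probability is at most $\exp(-d^c)$.

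We write $M_S$ for a principal submatrix, $\psi_S$ for a restricted vector, and $\one_S$ for the coordinate projection. Matrices and vectors on subsets are extended by zero. The law of $H$ is invariant under conjugation by diagonal sign matrices.

Let $\psi=Gu$, and let $\psi'$ be the same vector for the matrix with the vertex $y$ removed. The Schur complement formula gives
\begin{equation}\label{eq:schur}
\psi=\psi'+g\,Ge_y,\qquad g=u_y+\sum_{z\ne y}H_{yz}\psi'_z .
\end{equation}
The quantities $\psi'$, $g$, $Ge_y/G_{yy}$ and $H_{yy}+1/G_{yy}$ do not depend on $H_{yy}$.

We use two facts from \cite{AWb}. \emph{Spectral averaging} \cite{SW}: if $\mu_t$ is the spectral measure of $M+tuu^T$ at $u$, then $\int_{\mathbb R}\mu_t\,dt$ is Lebesgue measure. \emph{Boole's inequality}: the Stieltjes transform of a finitely supported signed measure of total variation $v$ exceeds $t$ in modulus on a subset of $\mathbb R$ of measure at most $Cv/t$.

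\subsection{Small balls}

A function of $H$ that is $1$-Lipschitz in Hilbert--Schmidt norm is $\sqrt{2/d}$-Lipschitz in the underlying standard Gaussians. By \cite[Theorem 1.1]{BvH}, $\E\|H_S\|\le2+\eps+C_\eps\sqrt{\log|S|/d}$. Hence
\begin{equation}\label{eq:norm}
\Pp(\|H\|\ge C+t)\le e^{-dt^2/4},\qquad \Pp(\|H_S\|\ge2+\eps)\le N^{-c}\quad\text{if }|S|\le Q.
\end{equation}
In particular $\|H\|\le d$ w.o.p.

\begin{lemma}\label{lem:sc}
For a fixed polynomial $p$, $\langle u,p(H)u\rangle\to\int p\,d\mu_{sc}$ in probability, and $|p(H)_{xx}-\int p\,d\mu_{sc}|\le\eps$ with probability $1-N^{-c}$. If $z\ge2+\eps$, $S\supset B(x,\ell)$ and $|S|\le Q$, then $(z-H_S)^{-1}_{xx}$ is within $\eps$ of $\int(z-t)^{-1}\mu_{sc}(dt)$ with probability $1-N^{-c}$.
\end{lemma}

\begin{proof}
By sign invariance $\E p(H)$ is diagonal. By Wick's formula its diagonal entries are $\int p\,d\mu_{sc}+O(1/d)$. The Gaussian Poincar\'e inequality and \eqref{eq:norm} bound the variance of $\langle u,p(H)u\rangle$ by $C/d$. The entry $p(H)_{xx}=p(H_S)_{xx}$ is $C$-Lipschitz on $\{\|H_S\|\le3\}$. Gaussian concentration for a Lipschitz extension gives the second claim. The last follows by polynomial approximation.
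\end{proof}

\begin{lemma}\label{lem:haz}
Let $B=B_x$, let $\Sigma\ge-1$ be a deterministic symmetric matrix on $B$, and let $p(t)=\Pp(\lm(H_B+\Sigma)\ge t)$. If $p(E-c_0)\le1/2$ for a fixed $c_0>0$, then
\[
cd\le-(\log p)'(t)\le Cd\qquad\text{for almost every }t\in[E-c_0/2,E+1].
\]
\end{lemma}

\begin{proof}
Let $g=\Phi^{-1}(1-p)$, where $\Phi$ is the normal distribution function. Ehrhard's inequality \cite{Ehr} shows that $g$ is concave, because $\lm$ is convex. Gaussian isoperimetry gives $g'\ge\sqrt{d/2}$. Moreover $g(E-c_0)\ge0$, and $p(t)\ge\Pp(H_{xx}\ge t+1)\ge e^{-Cd}$. So $g\asymp\sqrt d$ on the stated interval, and $g'\asymp\sqrt d$ there by concavity. Finally $-(\log p)'\asymp gg'$.
\end{proof}

We write $q=q(E)=\Pp(\lm(H_{B_x})\ge E)$. The lemma applies with $\Sigma=0$, and $N^{-C}\le q\le N^{-c}$.

\subsection{Anticoncentration}

Write $H=\bar H+V$, where $\bar H$ and $V$ are independent and distributed as $\sqrt{1-d^{-20}}\,H$ and $d^{-10}H$. Then $\|V\|\le d^{-9}$ w.o.p., and $V_{xy}$ has density at most $d^{11}$ for $x\sim y$. We will define unlikely events through $\bar H$, so that $V$ keeps its law when we condition on them.

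\begin{lemma}\label{lem:uc}
Let $M=M_0-V_S$, where $M_0$ is a deterministic symmetric matrix on $S$.
\begin{itemize}
\item[\rm(a)] $\Pp(\|M^{-1}\|\ge t)\le2d^{11}|S|/t$. This also holds given the off-diagonal entries of $V$.
\item[\rm(b)] Let $S=B_x$, $\|M_0\|\le2d$ and $\gamma\in\mathbb R^S$. With probability $1-Q/\omega$ we have $\|M^{-1}\|\le\omega$ and $|(M^{-1}\gamma)_w|\ge\omega^{-7r}\|\gamma\|$ for all $w\in S$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is Wegner's estimate: apply spectral averaging to each diagonal entry.

For (b), let $\varphi=M^{-1}\gamma$ and take distinct neighbours $y,z\in S$. Let $M'$ be $M$ with $y$ removed, and write $\varphi=\varphi'+gM^{-1}e_y$ as in \eqref{eq:schur}. The variable $g$ is affine in $V_{yz}$ with slope $\varphi'_z$. So with probability $1-Q/\omega$,
\[
|\varphi'_z|\le\omega|g|,\qquad\|M^{-1}\|,\ \|M'^{-1}\|\le\omega,\qquad\|M\|\le3d.
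\]
Then $|g|=|\varphi_y|/|(M^{-1})_{yy}|\le Cd^2\omega|\varphi_y|$, and so $|\varphi_z|\le2\omega|g|\le\omega^3|\varphi_y|$. Take a union bound over all such pairs. Some coordinate of $\varphi$ has modulus at least $\|\gamma\|/Q$, and it is joined to $w$ by a path in $S$ of length at most $2r$.
\end{proof}

\section{Pruning and the defect set}\label{sec:prune}

A matrix has \emph{range} $t$ if its $(x,y)$ entry vanishes whenever $y\notin B(x,t)$.

\begin{proposition}\label{prop:lg}
W.o.p.\ the following holds for all $a\in\mathcal I$ and all $S\subset[N]$. If $\lm(H_{S\cap B_x})\le E-d^{-3}$ for every $x\in S$, then $0<(E-H_S)^{-1}\le d^6$, and $(E-H_S)^{-1}$ is within $e^{-c\ell}$ in norm of a matrix of range $r$.
\end{proposition}

\subsection{Brownian pruning}

\begin{lemma}\label{lem:prune}
On an enlarged probability space there is a random set $D_0$ such that $\|H_{D_0^c}\|\le E_0$ w.o.p.\ and $\Pp(x\in D_0)\le N^{-c}$. The events $\{x\in D_0\}$ are independent for vertices at mutual distance greater than $2\ell$.
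\end{lemma}

\begin{proof}
It suffices to bound $\lm$, and then to take the union with the corresponding set for $-H$. Write $E_0=\rho_b+2\eps$ with $b>1$ and $\eps>0$. Let $\kappa=(\rho_b-2)/2$ and $z_t=b+t(b^{-1}+2\eps)$ for $0\le t\le1$. Then $z_t\ge2\sqrt t+2\kappa$, and the Stieltjes transform at $z_t$ of the semicircle law of variance $t$ is at most $1/b$.

Let $H(t)$ be a Brownian motion with $H(1)=H$. Delete $x$ at the first time when, for $B=B(x,\ell)$,
\[
\|H(t)_B\|\ge z_t-\kappa\qquad\text{or}\qquad(z_t-H(t)_B)^{-1}_{xx}\ge b^{-1}+\eps.
\]
This rule uses the whole ball, including deleted vertices. Let $D_0$ be the set deleted by time $1$. The independence claim is clear. At a fixed time, \eqref{eq:norm} and Lemma \ref{lem:sc} keep both quantities a constant below their thresholds with probability $1-N^{-c}$. By L\'evy's maximal inequality and \eqref{eq:norm}, with the same probability $H(t)_B$ moves by at most $3\sqrt\tau$ during a given time interval of fixed length $\tau$. A finite grid of times gives $\Pp(x\in D_0)\le N^{-c}$.

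Let $S_t$ be the set of vertices present at time $t$, and let $\Gamma=(z_t-H(t)_{S_t})^{-1}$. Stop when $\|\Gamma\|$ reaches a large constant $L$. Before that time $0<\Gamma\le L$. For $x\in S_t$, let $\mu_x$ be the spectral measure of $\Gamma$ at $e_x$. The matrices $H(t)_{S_t}$ and $H(t)_{S_t\cap B}$ have the same moments at $x$ up to order $2\ell$, and the second has norm at most $z_t-\kappa$. Markov's inequality and the Neumann series truncated at order $\ell$ give
\begin{equation}\label{eq:mux}
\mu_x\big((2/\kappa,\infty)\big)\le e^{-c\ell},\qquad
\Gamma_{xx}\le(z_t-H(t)_{S_t\cap B})^{-1}_{xx}+o(1)\le b^{-1}+\eps+o(1).
\end{equation}
The last step uses $(M_S)^{-1}\le(M^{-1})_S$ for $M>0$.

Let $p=\lceil d^2\rceil$. By interlacing, deletions do not increase $\|\Gamma\|$ or $\tr\Gamma^p$. Between deletions, the drift of $p^{-1}\tr\Gamma^p$ is
\[
-(b^{-1}+2\eps)\tr\Gamma^{p+1}+\frac12\sum_{j=1}^{p+1}\sum_{x,y}P_{xy}\Big[(\Gamma^j)_{xx}(\Gamma^{p+2-j})_{yy}+(\Gamma^j)_{xy}(\Gamma^{p+2-j})_{xy}\Big].
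\]
The matrix $(P_{xy}\Gamma_{xy})$ has absolute row sums at most $L/\sqrt d$. So the terms $j=1$ and $j=p+1$ contribute at most $(b^{-1}+\eps+o(1))\tr\Gamma^{p+1}$.

Expand the other terms in eigenvectors $\phi,\phi'$ of $\Gamma$, and use $2|\phi_x\phi_y\phi'_x\phi'_y|\le\phi_x^2\phi_y'^2+\phi_y^2\phi_x'^2$. They contribute at most
\[
\sum_{x,y}P_{xy}\iint k\,d\mu_x\,d\mu_y,\qquad k(g,g')=\sum_{j=2}^pg^jg'^{\,p+2-j}.
\]
For $0<g'\le g\le L$ and $L$ large,
\[
k(g,g')\le g^{p+1}\Big(\frac\eps4+pL\,\one_{g'>2/\kappa}\Big)+p(L/2)^{p+2}.
\]
This is clear if $g\le L/2$ or $g'>2/\kappa$, and otherwise $k\le8\kappa^{-2}g^p$. By symmetry and \eqref{eq:mux}, these terms contribute at most $(\eps/2+o(1))\tr\Gamma^{p+1}+pN(L/2)^{p+2}$.

The drift of $\tr\Gamma^p$ is therefore at most $p^2N(L/2)^{p+2}$. The process stops by time $1$ with probability at most $L^{-p}\big(N+p^2N(L/2)^{p+2}\big)\le e^{-cd^2}$. If it does not stop, then $\lm(H_{D_0^c})<z_1=E_0$.
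\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lg}]
Link two points of $D_0$ if their distance is at most $3\ell$. Suppose the cluster of $x$ leaves $B(x,6\ell^2)$. Then it meets each shell $B(x,6\ell i)\setminus B(x,6\ell i-3\ell)$, $1\le i\le\ell$. The probability that this happens for some $x$ is at most $N(QN^{-c})^\ell$. So w.o.p.\ it does not happen.

Let $S_0=S\cap D_0$, $S_1=S\setminus D_0$ and $\Gamma=(E-H_{S_1})^{-1}$. Then $0<\Gamma\le C$, and $\Gamma$ is within $e^{-c\ell}$ of $\widetilde\Gamma=\sum_{k<\ell}E^{-k-1}H_{S_1}^k$. Let
\[
M(S)=E-H_{S_0}-H_{S_0S_1}\Gamma H_{S_1S_0},
\]
and define $\widetilde M(S)$ by using $\widetilde\Gamma$ instead. The matrix $\widetilde M(S)$ is block diagonal over the clusters. Its block containing $x$ is also a principal block of $\widetilde M(S\cap B_x)$. By hypothesis the Schur complement $M(S\cap B_x)$ is at least $d^{-3}$. Hence $\widetilde M(S)$ and $M(S)$ are at least $d^{-3}/2$. Now
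\[
(E-H_S)^{-1}=\Gamma+(1+\Gamma H)\,M(S)^{-1}\,(1+H\Gamma).
\]
This gives the bound $d^6$. Replacing $\Gamma,M$ by $\widetilde\Gamma,\widetilde M$ gives the approximation of range $r$.
\end{proof}

\subsection{Defects and the density of states}

The \emph{defects} at energy $E$ are
\[
D=D(E)=\{x:\lm(\bar H_{B_x})\ge E-d^{-2}\}.
\]
By Lemma \ref{lem:haz}, $\Pp(x\in D)\le Cq$. Let $G^0=(E-H_{D^c})^{-1}$ if this matrix is positive with norm at most $d^6$, and let $G^0=0$ otherwise. W.o.p.\ Proposition \ref{prop:lg} applies to $S=D^c$ for all $E$.

By interlacing, $H$ then has at most $|D|$ eigenvalues above $E$. Conversely, take $N/Q$ disjoint and non-adjacent balls $B_x$. Interlacing shows that the number of eigenvalues above $E$ dominates a binomial variable with parameters $N/Q$ and $q$. Thus
\begin{equation}\label{eq:nu}
q/Q\le\nu(E)\le Cq,\qquad\text{and w.h.p. }\#\{j:\lambda_j\ge E\}\ge Nq/Q\ \text{ if }Nq\ge N^c.
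\end{equation}
In the same way Lemma \ref{lem:prune} gives $\nu(E_0)\le N^{-c}$.

The terms $k\ge Cd$ of $\Theta_a$ change $\Lambda_a(u)\ge1$ by at most $1/2$. With Lemma \ref{lem:haz} this gives
\begin{equation}\label{eq:cont}
|\log R_a(u)-\log R_b(u)|\le(C|a-b|+o(1))\log N\qquad(a,b\in\mathcal I).
\end{equation}
Finally, a unit eigenvector $\phi$ with eigenvalue $E$ satisfies $\phi=(1+G^0H)\phi_D$. Write $A^+$ for the $(r+1)$-neighbourhood of $A$. W.o.p., for all such eigenvectors and all sets $A$,
\begin{equation}\label{eq:semi}
\|\phi_A\|\le d^8\|\phi_{D\cap A^+}\|+e^{-c\ell}.
\end{equation}

\section{Comparison with the Markov chain}\label{sec:comp}

\subsection{Upper bound}

\begin{proposition}\label{prop:up}
For every $\eps>0$, w.o.p.\ $(G^0u)_x^2\le N^\eps(f_x+N^{-4})$ for all $x$.
\end{proposition}

\begin{proof}
Fix an integer $p\ge2$ and a small $\eps$. Write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, and set
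\[
\psi=G^0u,\qquad T_x=u_x^2+\sum_zP_{xz}\psi_z^2,\qquad h=(f+N^{-4})^{1-\eps},\qquad M=\max_x\frac{\|T_x\|_p}{h_x}.
\]
We show that $M\le C$. This suffices, since $\psi_x^2\le KdT_x$ and $p,\eps$ are arbitrary. We may assume $M\ge1$. Events that fail w.o.p.\ contribute negligibly below, because $\|G^0\|\le d^6$ and $h\ge N^{-4}$. By \eqref{eq:f} and Jensen's inequality,
\begin{equation}\label{eq:h}
m^2Ph\le a^{-2\eps}h,\qquad u^2\le Ch,\qquad h_y\le Cd^{1-\eps}h_x\ \text{ for }y\sim x.
\end{equation}

Fix $y$. Define $D'$, $\psi'$ and $T'$ by the same construction with $y$ removed from $\bar H$ and $H$. They are independent of row $y$. Let $g=u_y+\sum_zH_{yz}\psi'_z$. Given the entries outside row $y$, it is Gaussian with second moment $T'_y$.

For a small $\eps'>0$, let $\mathcal R$ be the event that $H$ and $\bar H$ have norm at most $E_0$ on $B(y,2r)$ and that $(E-H_{B_y})^{-1}_{yy}\le m+\eps'$. Then $\Pp(\mathcal R^c)\le N^{-c}$. On $\mathcal R$ we have $D'=D$ and $D\cap B_y=\emptyset$. By Proposition \ref{prop:lg}, $G^0e_y$ is supported in $B_y$ up to an error $e^{-c\ell}$, so it equals $(E-H_{B_y})^{-1}e_y+o(1)$. Thus on $\mathcal R$,
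\begin{equation}\label{eq:onR}
\psi=\psi'+g\,G^0e_y,\qquad\|G^0e_y\|\le C,\qquad|\psi_y|\le(m+2\eps')|g|.
\end{equation}

To handle $\mathcal R^c$, resample $\bar H$ and $V$ inside $B(y,2r)$. This gives a copy $(\tilde\psi,\tilde T)$ of $(\psi,T)$ that is independent of $\mathcal R$. The original, the resampled and the reduced configuration have the same defects outside $B(y,3r)$. So the restriction of $\tilde\psi$ to $B(y,3r)^c$ solves the equations for $\psi$ and for $\psi'$ outside $B(y,3r+1)$. Both inverses have norm at most $d^6$. Hence for $z\in B(y,2)$ we have $\psi_z^2+\psi_z'^2\le Q\sum_{x\in B(y,4r)}\tilde T_x$ w.o.p. By independence and \eqref{eq:h},
\begin{equation}\label{eq:offR}
\|\one_{\mathcal R^c}(\psi_z^2+\psi_z'^2)\|_p\le N^{-c}Mh_y.
\end{equation}

For $x\sim y$, \eqref{eq:onR} and \eqref{eq:offR} give
\[
\big\|\sqrt{T_x}-\sqrt{T'_x}\big\|_{2p}\le Cd^{-1/2}\|g\|_{2p}+N^{-c}\sqrt{Mh_y},\qquad\text{while}\quad\|g\|_{2p}^2\le C\|T'_y\|_p.
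\]
Taking $x=y$ shows $\|T'_y\|_p\le(1+o(1))Mh_y$. For general $x\sim y$ the first bound is then $o(\sqrt{Mh_x})$, by the last inequality in \eqref{eq:h}. So, by H\"older's inequality, we may replace $T_x$ by $T'_x$ in $\E[g^2T_x^{p-1}]$. Since $\E[g^2T_x'^{\,p-1}]=\E[T'_yT_x'^{\,p-1}]$, we get
\[
\E[\psi_y^2T_x^{p-1}]\le\big((m+2\eps')^2+o(1)\big)\,Mh_y\,(Mh_x)^{p-1}.
\]
Multiply by $P_{xy}$ and sum over $y$. For small $\eps'$, \eqref{eq:h} gives $\E T_x^p\le(Mh_x)^p(C/M+a^{-\eps})$. At a maximizing $x$ this reads $1\le C/M+a^{-\eps}$, so $M\le C$.
\end{proof}

\subsection{Lower bound}

The lower bound concerns the full resolvent, whose norm can be very large. We first show that it is regular on a typical ball. Let $\Pi$ be the spectral projection of $H$ onto $[-E_0,E_0]^c$, and set $H^\flat=H(1-\Pi)$ and $G^\flat=(E-H^\flat)^{-1}$. Then $c\le G^\flat\le C$. For a small $\eps'>0$ define
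\[
\mathcal G_y=\Big\{\|(G-G^\flat)_{B_y}\|+\|(H-H^\flat)_{B_y}\|\le d^{-10},\quad|G^\flat_{yy}-m|\le\eps'\Big\}.
\]

\begin{lemma}\label{lem:good}
For all $E$ outside a deterministic set $\mathcal E$ of measure at most $N^{-c}$, and all $y$, we have $\Pp(\mathcal G_y^c)\le N^{-c}$.
\end{lemma}

\begin{proof}
By transitivity $\E\Pi_{xx}=2\nu(E_0)\le N^{-c}$. This controls $(H-H^\flat)_{B_y}$. With Lemma \ref{lem:sc} and polynomial approximation it also controls $G^\flat_{yy}$. Next, $G-G^\flat=\Pi G-\Pi/E$. The entry $(\Pi G)_{xz}$ is the Stieltjes transform of a measure of total variation at most $\Pi_{xx}+\Pi_{zz}$. Boole's inequality gives $\int\Pp(\mathcal G_y^c)\,dE\le QN^{-c}$. The integrand does not depend on $y$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{prop:low}
Let $\eps>0$ and let $\eps'$ be small enough. If $E\notin\mathcal E$ and $f_x\ge N^{-4}$, then $\|(Gu)_{B_x}\|^2\ge N^{-\eps}f_x$ with probability $1-N^{-c}$.
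\end{proposition}

\begin{proof}
Take $\eps\le1/4$ and $\kappa=N^{-10}$. For $s\in(0,1/4)$ set
\[
\psi=Gu,\quad T_x=\kappa+u_x^2+\sum_zP_{xz}\psi_z^2,\quad h=f^{1+\eps},\quad Y_x=(h_x/T_x)^s,\quad J=\max_x\E Y_x.
\]
We have $Y_x\le CN^{10s}$. Once $\eps'$ is fixed, we choose $s$ so small that $N^{10s}\Pp(\mathcal G_y^c)\le N^{-c}$. We claim that $J\le d$. Then $T_x\ge N^{-\eps}h_x\ge N^{-5\eps}f_x$ with probability $1-N^{-c}$. Since $u=(E-H)\psi$, w.o.p.\ $T_x\le\kappa+Cd^2\|\psi_{B_x}\|^2$, and the proposition follows.

\emph{Removing one vertex.} Suppose $J>d$. Fix $y\sim x$, and use primes for the quantities built from $\psi'$ in \eqref{eq:schur}. Let $\E_y$ be the expectation over row $y$, and put
\[
\chi=\frac{g^2+\kappa}{T'_y},\qquad\zeta=\frac{P_{xy}T'_y}{T'_x},\qquad Z=\zeta\chi.
\]
As $g$ is conditionally Gaussian, $\E_y\chi=1$ and $\E_y(\chi^2+\chi^{-1/4})\le C$. On $\mathcal G_y$ we have $\|G_{B_y}\|\le C$ and $G_{yy}\ge m-2\eps'$. There \eqref{eq:schur} and (A2) give
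\begin{equation}\label{eq:F}
P_{xy}(\psi_y^2+\kappa)\ge(m-2\eps')^2ZT'_x,\qquad F_-(Z)\le T_x/T'_x\le F_+(Z),
\end{equation}
where $F_+(Z)=(1+C\sqrt Z)^2$ and $F_-(Z)=\max\{(1-C\sqrt Z)_+^2,cZ\}$. Both functions are comparable to $1+Z$. By the choice of $s$, using \eqref{eq:F} inside the expectations below costs only $O(N^{-c})$. When $x=y$ we have $Z\le\chi/d$, so
\begin{equation}\label{eq:Yp}
\E Y'_y\le(1+o(1))J.
\end{equation}

Now let $x$ attain the maximum $J$. Put $\theta=d^{-\eps/4}$ and $\pi_y=m^2P_{xy}f_y/f_x$. There are three cases.

\emph{Case 1: $u_x^2\ge\theta f_x$.} Then $Y_x\le(C/\theta)^s\le d$, a contradiction.

\emph{Case 2: $\pi_y>\theta$ for some $y$.} Then $f_y\ge\theta df_x$, so $h_x/(P_{xy}h_y)\le\theta^{-1}(\theta d)^{-\eps}=o(1)$. On $\mathcal G_y$ we have $T_x\ge cP_{xy}T'_y\chi$, hence $Y_x\le o(1)Y'_y\chi^{-s}$. By \eqref{eq:Yp} we get $J=o(J)$, a contradiction.

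\emph{Case 3: all $\pi_y\le\theta$ and $\sum_y\pi_y\ge1-\theta$.} We consider only $y$ with $\pi_y>0$. Let $\pi_y^*=\pi_y\min\{(f_y/f_x)^\eps,2\}$. Then $\pi_y^*\le2\theta$ and $\pi^*_y\le m^2P_{xy}h_y/h_x$. We have $\min\{t^{-\eps},2\}\ge1+\eps(1-t)$ for $t>0$, and $\sum_y\pi_yf_x/f_y\le m^2$. Therefore
\begin{equation}\label{eq:gain}
\sum_y\pi_y^*\ge1+\eps(1-m^2)-o(1).
\end{equation}
Let $\Psi_1=\E_y[ZF_+(Z)^{-1-s}]$ and $\Psi_2=\E_y[F_-(Z)^{-s}]$. We claim that
\begin{equation}\label{eq:Psi}
m^2\,Y'_x\Psi_1\ge\pi_y^*\Big[\Big(1+\frac1s-o(1)\Big)Y'_x\Psi_2-\frac1sY'_y\Big].
\end{equation}
If $\zeta\le\sqrt\theta$, then $\Psi_1=(1+o(1))\zeta$ and $\Psi_2=1+o(1)$. Also $m^2\zeta\ge\pi_y^*t$ with $t=(Y'_x/Y'_y)^{1/s}$. So \eqref{eq:Psi} follows from $t\ge1+1/s-t^{-s}/s$. If $\zeta>\sqrt\theta$, then $\Psi_1\ge c\zeta(1+\zeta)^{-1-s}$ and $\Psi_2\le C(1+\zeta)^{-s}$. So $\Psi_1\ge c\sqrt\theta\,\Psi_2$, and \eqref{eq:Psi} follows from $\pi^*_y\le2\theta$.

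By \eqref{eq:F}, $\E[Y'_x\Psi_2]\ge J-o(1)$. With \eqref{eq:Yp} and \eqref{eq:Psi} this gives $m^2\E[Y'_x\Psi_1]\ge(1-o(1))\pi_y^*J$. Using \eqref{eq:F} once more,
\[
J\ge\sum_y\E\Big[Y_x\frac{P_{xy}(\psi_y^2+\kappa)}{T_x}\Big]\ge(1-2a\eps')^2(1-o(1))\,J\sum_y\pi_y^*.
\]
This contradicts \eqref{eq:gain} if $\eps'$ is small in terms of $\eps$ and $\mathcal I$.
\end{proof}

\section{The localized phase}\label{sec:loc}

\begin{proposition}\label{prop:loc}
Suppose $R_a\le N^{-\delta}$, and let $\eps>0$. Then
\begin{gather}
\Pp\big(\|Gu-G^\flat u\|>N^\eps R_a(u)+N^{-c}\big)\le N^{-c},\label{eq:L1}\\
\Pp\big(y\in D,\ \|(Ge_y)_{D\setminus B(y,2r)}\|>N^{-c}\|Ge_y\|\big)\le qN^{-c}.\label{eq:L2}
\end{gather}
\end{proposition}

\begin{proof}
Take $\eps<\min\{\delta/8,1/2\}$ and $s=1-\eps$. Let $\widehat H=(H+HG^0H)_D$ and $v=(u+HG^0u)_D$. Whenever $G^0$ is the inverse of $E-H_{D^c}$,
\begin{equation}\label{eq:eff}
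G_D=(E-\widehat H)^{-1},\qquad Gu=G^0u+(1+G^0H)G_Dv.
\end{equation}
Let $\E_D$ be the expectation over the entries $V_{xx}$, $x\in D$, with $\bar H$ and all other entries of $V$ fixed. By Proposition \ref{prop:up} and \eqref{eq:f} there is an event $\Omega$ of overwhelming probability, not depending on these entries, on which \eqref{eq:eff} holds and
\[
|\widehat H_{xy}|\le k_{xy}:=N^\eps\big((\Theta_a)_{xy}+N^{-4}\big)^{1/2}\quad(x\ne y),\qquad|v_x|\le k_x:=N^\eps(f_x+N^{-4})^{1/2}.
\]
These weights change by a factor at most $Q$ when an index moves by $2r$.

For $S\subset D$ let $\chi^S=(E-\widehat H_S)^{-1}v_S$. For $x\in S$ and $B=S\cap B(x,2r)$, block inversion gives
\[
\chi^S_B=\big((E-\widehat H_S)^{-1}\big)_B\,\big(v_B+\widehat H_{B,S\setminus B}\,\chi^{S\setminus B}\big).
\]
The second factor does not depend on $(V_{zz})_{z\in B}$. By Lemma \ref{lem:uc}(a), the norm of the first has $s$-th moment at most $Q$ in these variables. Iterating, we get on $\Omega$
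\begin{equation}\label{eq:path}
\E_D|(G_Dv)_x|^s\le\sum_{n\ge1}Q^n\sum_{x_1=x,\,x_2,\dots,x_n}\ \prod_{i\le n}\one_{x_i\in D}\prod_{i<n}k_{x_ix_{i+1}}^s\ \|v_{B(x_n,2r)}\|^s,
\end{equation}
where the $x_i$ are at mutual distance greater than $2r$. For such points the events $\{x_i\in D\}$ are independent. By H\"older's inequality and \eqref{eq:nu},
\[
Qq\sum_yk_{xy}^s\le N^{3\eps}R_a\le N^{-\delta/2},\qquad Qq\sum_xk_x^s\le N^{3\eps}R_a(u)^s.
\]
Bound $v$ by its weights in \eqref{eq:path}, take expectations, and sum the geometric series. This gives
\[
\E\,\one_\Omega\|G_Dv\|^s\le\E\,\one_\Omega\sum_x|(G_Dv)_x|^s\le2N^{3\eps}R_a(u)^s.
\]
By \eqref{eq:eff}, $\|Gu-G^0u\|\le N^{9\eps}R_a(u)$ with probability $1-N^{-c}$.

Next we compare $G^0u$ with $G^\flat u$. Since $(E-H)G^\flat u=u-H\Pi u/E$, w.o.p.
\[
\|G^0u-G^\flat u\|\le d^8\big(\|\Pi u\|+\|\one_DG^\flat u\|\big).
\]
By sign invariance and transitivity, $\E\Pi$ and $\E[G^\flat\one_DG^\flat]$ are multiples of the identity. Taking traces gives $\E\|\Pi u\|^2=2\nu(E_0)$ and $\E\|\one_DG^\flat u\|^2\le Cq$. Both are at most $N^{-c}$. This proves \eqref{eq:L1}, as $\eps$ is arbitrary.

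Finally apply \eqref{eq:path} with $x=y$ and with $e_w$ in place of $v$, and sum over $w\in D\setminus B(y,2r)$. The term $n=1$ vanishes, so
\[
\E\,\one_\Omega\one_{y\in D}\sum_{w\in D\setminus B(y,2r)}|G_{yw}|^s\le QqN^{-\delta/2}.
\]
Since $\|Ge_y\|\ge1/(2d)$ w.o.p., Markov's inequality gives \eqref{eq:L2}.
\end{proof}

\section{Resonant delocalization}\label{sec:deloc}

In this section $\eps>0$ is small and fixed, and $E\notin\mathcal E$ as in Proposition \ref{prop:low}.

\subsection{Creating one resonance}

Fix $y$ and write $B=B_y$. Let $\Pp_B$ and $\E_B$ denote probability and expectation given the entries outside $B\times B$. Put $\Gamma=(E-H_{B^c})^{-1}$ and
\[
\Sigma=(H\Gamma H)_B,\quad\mathcal P=(1+\Gamma H)\one_B,\quad\beta_y=\|\mathcal P\|\ge1,\quad\gamma=\mathcal P^Tu.
\]
None of these depends on $H_B$. With $\psi=Gu$, block inversion gives
\begin{equation}\label{eq:block}
G_B=(E-H_B-\Sigma)^{-1},\qquad G\one_B=\mathcal PG_B,\qquad\psi_B=G_B\gamma,\qquad\psi=\Gamma u+\mathcal P\psi_B.
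\end{equation}
On $\mathcal G_y$ we have $c\le G_B\le C$. Also $(G^\flat_B)^{-1}\le E-H^\flat_B$, so $(G_B)^{-1}\le E-H_B+d^{-9}$. Thus on $\mathcal G_y$,
\[
-d^{-9}\le\Sigma\le C,\qquad\lm(H_B+\Sigma)\le E-c.
\]
Let $\mathcal O_y=\{\Pp_B(\mathcal G_y)\ge1/2\}$, so that $\Pp(\mathcal O_y^c)\le N^{-c}$. On $\mathcal O_y$ the bounds on $\Sigma$ hold, and Lemma \ref{lem:haz} applies under $\Pp_B$.

\begin{lemma}\label{lem:one}
On $\mathcal O_y$, for $N^{-10}\le\eta\le d^{-3}$,
\[
\Pp_B\big(\|\psi_B\|\ge\omega^{-9r}\|\gamma\|/\eta\big)\ge c\eta q.
\]
\end{lemma}

\begin{proof}
Let $p=\Pp_B(\lm(H_B+\Sigma)\ge E)$. Then $p\ge q(E+d^{-9})\ge cq$. Consider
\[
\mathcal A=\{E-\eta\le\lm(H_B+\Sigma)<E\},\qquad\bar{\mathcal A}=\{\lm(\bar H_B+\Sigma)\ge E-d^{-2},\ \|\bar H_B\|\le d\}.
\]
By Lemma \ref{lem:haz}, $\Pp_B(\mathcal A)\ge\eta p$ and $\Pp_B(\bar{\mathcal A})\le Cp$. W.o.p.\ $\mathcal A$ implies $\bar{\mathcal A}$. On $\mathcal A$ the matrix $G_B$ is positive with norm at least $1/\eta$, so $G_{ww}\ge1/(|B|\eta)$ for some $w\in B$.

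Write $\psi_w=G_{ww}g_w$ as in \eqref{eq:schur}, and condition on a value of $\bar H_B$ in $\bar{\mathcal A}$. By Lemma \ref{lem:uc}(b), the event $|g_w|<\omega^{-8r}\|\gamma\|$ has probability at most $Q/\omega$. This event does not depend on $V_{ww}$. Given all other variables, $G_{ww}\ge1/(|B|\eta)$ has probability at most $Q\eta$. So the $\Pp_B$-probability that $\bar{\mathcal A}$ holds and both events occur for some $w$ is at most $Q\eta p/\omega=o(\eta p)$. On the rest of $\mathcal A\cap\bar{\mathcal A}$, some $|\psi_w|$ has the required size.
\end{proof}

\subsection{The first-moment inequality}

\begin{proposition}\label{prop:first}
Let $L$ be a random variable such that $\Pp(\|G\one_{B_y}\|>L)\le\pi$ for every $y$. Then with probability at least $1-2\pi-N^{-c}$,
\[
L\max\{L,\|Gu\|\}\ge N^{-3\eps}R_a(u).
\]
\end{proposition}

\begin{proof}
Let $\eta_y=d^{-3}\min\{1,\beta_y\|\gamma\|/\|\Gamma u\|\}$. It does not depend on $H_B$. On the event of Lemma \ref{lem:one} with $\eta=\eta_y$, \eqref{eq:block} gives $\|\psi\|\le2\omega^{9r}\beta_y\|\psi_B\|$. So on $\mathcal O_y'=\mathcal O_y\cap\{\eta_y\ge N^{-10}\}$,
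\[
\E_B\frac{\|\psi_B\|^2}{\|\psi\|^2}\ge N^{-o(1)}\frac{q\eta_y}{\beta_y^2}.
\]
Since $\sum_y\|\psi_{B_y}\|^2\le Q\|\psi\|^2$, we obtain
\begin{equation}\label{eq:first}
\E\sum_y\one_{\mathcal O'_y}\frac{q\eta_y}{\beta_y^2}\le N^{o(1)}.
\end{equation}

For $y$ with $f_y\ge N^{-4}$, let $\mathcal H_y$ be the event that $\mathcal O_y\cap\mathcal G_y$ holds and
\[
\|G\one_{B_y}\|\le L,\qquad\|\psi_{B_y}\|\ge N^{-\eps}\sqrt{f_y},\qquad\|\psi\|\le N^2.
\]
By Proposition \ref{prop:low} and Lemma \ref{lem:uc}(a), $\Pp(\mathcal H_y^c)\le\pi+N^{-c}$. On $\mathcal H_y$, \eqref{eq:block} gives $\|\gamma\|\ge c\|\psi_B\|$, $\beta_y\le CL$ and $\|\Gamma u\|\le\|\psi\|+\beta_y\|\psi_B\|$. Hence
\[
\eta_y\ge cd^{-3}\min\Big\{1,\frac{\beta_y\|\psi_B\|}{\|\psi\|}\Big\}\ge N^{-10},\qquad
\frac{\eta_y}{\beta_y^2}\ge\frac{cd^{-3}N^{-\eps}\sqrt{f_y}}{L\max\{L,\|\psi\|\}}.
\]
The vertices with $f_y<N^{-4}$ contribute at most $1/N$ to $\Lambda_a(u)$. By Markov's inequality, $\sum_y\one_{\mathcal H_y}\sqrt{f_y}\ge\Lambda_a(u)/3$ with probability $1-2\pi-N^{-c}$. The sum in \eqref{eq:first} is at most $N^\eps$ with probability $1-N^{-c}$. Compare the two bounds and use $q\ge c\nu(E)$.
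\end{proof}

\subsection{Comparison of the columns of the resolvent}

On $\mathcal O_y$, apply Lemma \ref{lem:uc}(b) to a top right singular vector of $\mathcal P$. Given the entries outside $B\times B$ and any $\bar H_B$ of norm at most $d$, with probability $1-Q/\omega$ we get
\begin{equation}\label{eq:cols}
\|G_B\|\le\omega,\qquad\omega^{-7r}\beta_y\le\|Ge_w\|\le\|G\one_B\|\le\omega\beta_y\quad\text{for all }w\in B.
\end{equation}

\begin{lemma}\label{lem:const}
Assume \eqref{G}. There is a random variable $L$ such that for each $y$, outside a rare event,
\[
N^{-\eps}L\le\|Ge_y\|\le\|G\one_{B_y}\|\le L.
\]
Moreover $\|Gu\|\ge N^{-3\eps}L$ w.h.p.
\end{lemma}

\begin{proof}
Let $\xi_x=\log\|Ge_x\|$, let $\bar\xi$ be the smallest median of $(\xi_x)_x$, and let $p=d^{\alpha/2}$. By \eqref{eq:norm} and Lemma \ref{lem:uc}(a), $\|\xi_x\|_{2p}\le Cd$. For $x\sim y$, \eqref{eq:cols} gives
\[
\E|\xi_x-\xi_y|^p\le(8rd^\alpha)^p+(Cd)^p(Q/\omega)^{1/2}\le d^{2\alpha p}.
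\]
Following \cite{Mat}, apply the Poincar\'e inequality of $P$ to $\operatorname{sgn}(\xi-\bar\xi)|\xi-\bar\xi|^{p/2}$, which has median zero. With H\"older's inequality this gives
\[
\sum_x|\xi_x-\bar\xi|^p\le\Big(\frac{Cp}{\sqrt{1-\lambda_2(P)}}\Big)^p\sum_{x,y}P_{xy}|\xi_x-\xi_y|^p.
\]
By \eqref{G} and transitivity, $\|\xi_x-\bar\xi\|_p\le d^{1-2\alpha}$. So $|\xi_x-\bar\xi|\le3d^{1-2\alpha}$ outside an event of probability $e^{-p}$. By \eqref{eq:cols}, the first claim holds with $L=N^{\eps/2}e^{\bar\xi}$.

For the second claim, suppose first that $|u_y|\ge1/d$ for some $y$. Write $\psi=\psi'+gG_{yy}\varphi$, where $\varphi=Ge_y/G_{yy}$. The values of $G_{yy}$ for which $\|\psi\|\le|g|\|\varphi\|/d$ form an interval of length at most $2/d$ that does not depend on $H_{yy}$. On $\mathcal G_y$ this confines $H_{yy}$ to an interval of length $C/d$, which has probability $O(d^{-1/2})$. The variable $g$ is conditionally Gaussian with mean $u_y$, so $|g|\ge d^{-2}$ w.h.p. Hence $\|\psi\|\ge cd^{-3}\|Ge_y\|$ w.h.p.

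Now suppose $\|u\|_\infty<1/d$. Sign conjugation preserves $L$, so we may replace $u_x$ by $\epsilon_xu_x$ with independent uniform signs $\epsilon_x$. Let $\zeta$ be an independent standard Gaussian vector. Then $\langle\zeta,\psi\rangle=\sum_x\epsilon_xc_x$ with $c_x=u_x(G\zeta)_x$. W.h.p.\ the vertices with $|(G\zeta)_x|\ge N^{-2\eps}L$ carry half of the mass of $u^2$. The Kolmogorov--Rogozin inequality \cite[Chapter III]{Pet} states that
\[
\Pp_\epsilon\Big(\Big|\sum_x\epsilon_xc_x\Big|\le t\Big)\le Ct\Big(\sum_x\min\{c_x^2,t^2\}\Big)^{-1/2}.
\]
For $t=N^{-2\eps}L/d$ the right side is $O(1/d)$. Since $|\langle\zeta,\psi\rangle|\le d\|\psi\|$ w.h.p., the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
By Lemma \ref{lem:sc}, $\|G^\flat u\|^2\to\int(E-t)^{-2}\mu_{sc}(dt)=(a^2-1)^{-1}$ in probability. So \eqref{eq:L1} gives (i) and the upper bound in (ii). Applied to coordinate vectors, it also gives $\|G\one_{B_y}\|\le N^\eps$ with probability $1-N^{-c}$. Proposition \ref{prop:first} with $L=N^\eps$, together with $\|Gu\|\ge1/\|E-H\|$, gives the lower bound in (ii). Part (iii) follows from Proposition \ref{prop:first} and Lemma \ref{lem:const}. In each case we rename $\eps$.
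\end{proof}

We also need a version of (iii) in the presence of a defect. Assume \eqref{G} and take $u=e_y$. Proposition \ref{prop:first}, the first claim of Lemma \ref{lem:const} and \eqref{eq:cols} show that $\beta_y^2\ge N^{-6\eps}R_a$ outside a rare event. The event $\{y\in D\}$ depends only on $\bar H_B$, so it is independent of $\beta_y$ and $\mathcal O_y$. Since \eqref{eq:cols} holds conditionally on $\bar H_B$,
\begin{equation}\label{eq:D2}
\Pp\Big(y\in D,\ \frac{G_{yy}^2}{\|Ge_y\|^2}>\frac{N^{7\eps}}{R_a}\Big)\le q\exp(-d^c).
\end{equation}

\section{Eigenvectors}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:edge}}

We may assume $\eps<\delta/2$, and that $a$ is interior to $\mathcal I$. By \eqref{eq:cont} there is a fixed $\tau>0$ such that the resonance number varies by a factor at most $N^\eps$ over the energies in $J=[\rho_a,\rho_a+\tau]$. Write $q=q(\rho_a)$. By \eqref{eq:nu} and Lemma \ref{lem:haz}, w.h.p.\ at least $Nq/Q$ eigenvalues lie above $\rho_a$, and at most $N^{1-c}q$ lie above $J$.

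Let $\phi$ be a unit vector, $E\in J$ and $y\in D(E)$. Call $y$ \emph{bad} for $(E,\phi)$ if
\[
\|\phi_{D(E)\setminus B(y,2r)}\|>N^{-c}\quad\text{in case (i)},\qquad\phi_y^2>N^{8\eps}/R_a\quad\text{in case (ii)}.
\]
Almost surely, an eigenvector $\phi_j$ with $\phi_j(y)\ne0$ is proportional to the value at $E=\lambda_j$ of $G(E)e_y/G_{yy}(E)$. This vector and $D(E)$ do not depend on $V_{yy}$. Spectral averaging in $V_{yy}$ gives
\[
\E\sum_{\lambda_j\in J}\phi_j(y)^2\,\one\{y\text{ bad for }(\lambda_j,\phi_j)\}
\le d^{11}\int_J\Pp\Big(y\text{ bad for }\Big(E,\frac{Ge_y}{\|Ge_y\|}\Big)\Big)dE.
\]
By \eqref{eq:L2} in case (i) and \eqref{eq:D2} in case (ii), this is at most $q\exp(-d^c)$. On the set $\mathcal E$ we have used the bound $\Pp(y\in D)\le Cq$.

Sum over $y$ and apply Markov's inequality. W.h.p., all but $Nq\exp(-d^c/3)$ of these eigenvectors have mass at most $\exp(-d^c/3)$ on their bad vertices. The exceptions are a fraction $o(1)$. Let $\phi$ be any of the others.

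In case (i), \eqref{eq:semi} with $A=[N]$ gives $\|\phi_D\|\ge d^{-9}$, so some $y\in D$ is not bad. Now \eqref{eq:semi} with $A=B(y,4r)^c$ gives $\|\phi_A\|^2\le1/d$. Note that $4r\le(\log d)^7$.

In case (ii), let $|A|\le N^{-9\eps}R_a$. Then $\|\phi_{D\cap A^+}\|^2\le QN^{-\eps}+\exp(-d^c/3)$, and \eqref{eq:semi} gives $\|\phi_A\|^2\le1/d$. Since $\eps$ is arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm:bbp}}

Let $\mu=\sum_jw_j\delta_{\lambda_j}$ be the spectral measure of $X$ at $u$. Its Stieltjes transform is $F/(1-aF)$, where $F(z)=\langle u,(z-H)^{-1}u\rangle$. By Lemma \ref{lem:sc}, $F$ converges in probability to the semicircle transform off the real axis. So $\mu$ converges weakly in probability to the sum of a density on $[-2,2]$ and the atom $(1-a^{-2})\delta_{\rho_a}$.

Choose $\mathcal I$ with the range of $a$ in its interior. Apply Theorem \ref{thm:res} with $\delta/2$ and a small $\eps_1$. Let $U$ be the set of energies $\rho_b$, $b\in\mathcal I$, that are eigenvalues of $H$ or at which one of its three statements fails. This set does not depend on $a$, and its expected Lebesgue measure is $o(1)$. Spectral averaging in $a$ gives $\E\mu(U)=o(1)$. So for each small fixed $\tau$, w.h.p.\ the eigenvalues of $X$ in $[\rho_a-\tau,\rho_a+\tau]\setminus U$ have total weight $1-a^{-2}+o(1)$.

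Let $\lambda_j=\rho_b$ be one of them. Its eigenvector is proportional to $G(\lambda_j)u$, and $aF(\lambda_j)=1$. Therefore
\[
w_j=a^{-2}\|G(\lambda_j)u\|^{-2}.
\]
By \eqref{eq:cont}, $R_b(u)$ and $R_b$ agree with $R_a(u)$ and $R_a$ up to a factor $N^{C\tau+o(1)}$. For small $\tau$ and $\eps_1$, parts (i) and (iii) now follow from parts (i) and (ii) of Theorem \ref{thm:res}. Under the hypotheses of (ii), parts (ii) and (iii) of that theorem give $w_j\le N^{-c}$ for all these $j$. The rest of $\mu$ converges to a measure without atoms, so its largest atom tends to zero. This proves (ii).\qed

\appendix
\section{Explicit rates}\label{app}

\subsection{Proof of Proposition \ref{prop:rate}}

By \eqref{eq:nu} it suffices to find the rate of $q$. Let $B=B_x$.

\emph{Lower bound.} Let $h$ be the off-diagonal part of row $x$, and let $\Gamma=(E-H_{B\setminus x})^{-1}$. W.h.p.\ $0<\Gamma\le C$. By Lemma \ref{lem:sc} and a rank-one comparison, the average of $\Gamma_{yy}$ over the neighbours of $x$ is $m+o(1)$ w.h.p. The direction of $h$ is uniform and independent of $(\Gamma,H_{xx},\|h\|)$. So $\langle h,\Gamma h\rangle\ge(m-\eps)\|h\|^2$ w.h.p., independently of $(H_{xx},\|h\|)$. The Schur complement at $x$ gives
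\[
q\ge\tfrac12\,\Pp\big(H_{xx}+(m-\eps)\|h\|^2\ge E\big).
\]
Here $dH_{xx}\sim\mathcal N(0,2d)$ and $d\|h\|^2\sim\chi^2_{d-1}$. Cram\'er's theorem and $\eps\to0$ give $q\ge e^{-d(I(a)+o(1))}$.

\emph{Upper bound.} We use \cite[Corollary 2.2 and Lemma 2.4]{BBvH} in the following form. Let $|S|\le Q$, and let $A_0\ge0$ and $Z>0$ be deterministic matrices on $S$. Then with probability $1-N^{-c}$,
\[
\|A_0+H_S\|\le\lm\big(Z^{-1}+A_0+\E[H_SZH_S]\big)+\eps.
\]
Fix $1<b<b'<a$ and an integer $k$. For $F\subset B$ with $|F|\le k$, let $U$ be the set of neighbours of $F$ in $B\setminus F$. Take $S=B\setminus F$ and $A_0=b\one_U$. Let $Z$ be diagonal, equal to $1/(b'-b)$ on $U$ and to $1/b'$ elsewhere. Each vertex of $S$ has at most $Kk$ neighbours in $U$, so the right side is at most $\rho_{b'}+\eps+O(1/d)$. Thus w.h.p.
\begin{equation}\label{eq:typ}
H_{B\setminus F}+b\one_U\le E-c_1\qquad\text{for all }|F|\le k,
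\end{equation}
where $c_1=(E-\rho_{b'})/2$ does not depend on $k$.

Fix a large $C_0$. By Gaussian isoperimetry, outside an event of probability $e^{-C_0^2d/4}$ we have $H_B=H'+\Delta$, where $H'$ satisfies \eqref{eq:typ}, $\Delta$ is supported on the edges, and $\|\Delta\|_{HS}\le C_0$. Let $F$ be the set of rows of $\Delta$ with squared norm at least $C_0^2/k$, so that $|F|\le k$. The bound on common neighbours and the Cauchy--Schwarz inequality give
\[
\|\Delta_{B\setminus F}\|^4\le\tr\Delta_{B\setminus F}^4\le(1+K)\sum_{y\notin F}\|\Delta e_y\|^4\le(1+K)C_0^4/k.
\]
For large $k$ we get $E-H_{B\setminus F}>b\one_U$. Hence the restriction of $(E-H_{B\setminus F})^{-1}$ to $U$ is at most $1/b$. If $\lm(H_B)\ge E$, the Schur complement on $F$ then gives a unit vector $v\in\mathbb R^F$ with
\[
\langle v,H_Fv\rangle+b^{-1}\|H_{UF}v\|^2\ge E.
\]

For fixed $F$ and $v$ the two terms are independent. The first is Gaussian with variance at most $2/d$. The coordinates of $H_{UF}v$ are independent, and their variances are at most $1/d$ and sum to at most $1$. By convexity, the exponential moment of $\theta d$ times the left side is at most $e^{\theta^2d}(1-2\theta/b)^{-d/2}$. There are at most $Q$ sets $F$. Outside an event of probability $e^{-C_0^2d/4}$ we have $\|H_B\|\le C+C_0$, so a net of bounded size for $v$ suffices if we replace $E$ by $E-\eps$. Apply Chernoff's bound, and let $\eps\to0$, $C_0\to\infty$ and $b\to a$.\qed

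\subsection{Proof of \eqref{eq:S}}

We have $\Theta_a=a^2\int_0^\infty e^{-t(a^2-P)}dt$. Put $t=d\tau$ and $p_\tau=(1-e^{-2\tau})/2$. For vertices at Hamming distance $k$,
\[
(\Theta_a)_{xy}=a^2d\int_0^\infty e^{-d(a^2-1)\tau}p_\tau^k(1-p_\tau)^{n-k}\,d\tau.
\]
Up to factors $e^{o(n)}$, we may replace this integral, and the sum over $k$, by maxima. Hence
\[
\Lambda_a(e_x)=e^{o(n)}\max_\tau\,e^{-n(a^2-1)\tau/2}\big(\sqrt{p_\tau}+\sqrt{1-p_\tau}\big)^n.
\]
With $s=\sqrt{1-e^{-4\tau}}$ the exponential rate is $\frac12\log(1+s)+\frac{a^2-1}8\log(1-s^2)$. Its maximum is attained at $s=2/(a^2+1)$ and equals $S(a)$.\qed

\end{document}
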